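\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand\AND{\quad\text{and}\quad}
\newcommand\Ex{\mathsf{E}}
\newcommand\Prob{\mathsf{Pr}}
\newcommand\hor{\mathfrak{h}}
\newcommand\la{\lambda}
\newcommand\ep{\varepsilon}
\newcommand\ka{\kappa}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Lc{\mathcal L}
\newcommand\dist{\mathrm{dist}}

\numberwithin{equation}{section}

\newtheoremstyle{mythm}{9pt}{9pt}{\itshape}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}
\newtheoremstyle{mydef}{9pt}{9pt}{\normalfont}{0pt}{\bfseries}{}{ }
  {\thmnumber{(#2)}\thmname{ #1}\thmnote{ #3}}

\theoremstyle{mythm}
\newtheorem{thm}[equation]{Theorem.}
\newtheorem{pro}[equation]{Proposition.}
\newtheorem{lem}[equation]{Lemma.}
\newtheorem{cor}[equation]{Corollary.}
\theoremstyle{mydef}
\newtheorem{grp}[equation]{The group.}
\newtheorem{fou}[equation]{Fourier transform.}

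\begin{document}
\title[Random walks without ratio limits]
{Random walks on finitely presented groups without ratio limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a finitely generated group, we consider a symmetric, aperiodic random walk
with spectral radius $\rho$. The accumulation points of the ratios
$p^{(n)}(\cdot\,,e)/p^{(n)}(e,e)$ are $\rho$-harmonic functions, and the strong
ratio limit property says that there is only one. We show that this property
can fail, even for simple random walk on a finitely presented linear group.
The group is of the form $\Z^2 \rtimes (\Z^d * \Z^d)$, and at a generator, the
ratio oscillates between values close to $0$ and close to $1$. The same happens
in continuous time, so that Davies' conjecture on heat kernels is false for
Cayley graphs. Moreover, the return probabilities are comparable with
$\rho^n n^{-\alpha}$ for some $\alpha$, but not asymptotic to any multiple of
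that sequence. The proof analyses higher derivatives of the Green function by a
recursion along a tree whose vertices have infinite degree. Finally, we explain
why on any group, the ratios do converge at the generators for almost every
choice of symmetric weights.
\end{abstract}

\maketitle
\baselineskip 15pt

\section{Introduction}\label{sec:intro}

Let $\Gamma$ be a group with identity $e$, and let $\mu$ be a symmetric
probability measure whose support is a finite generating set. We consider the
random walk with transition probabilities $p(x,y) = \mu(x^{-1}y)$ and transition
operator
$$
Pf(x) = \sum_y p(x,y)f(y)\,,
$$
and we assume that it is aperiodic. A function $h$ with $Ph = \la \cdot h$ is
called \emph{$\la$-harmonic.} The smallest $\la$ for which there are positive
functions of this kind is the \emph{spectral radius} $\rho$.

For nearest neighbour random walks on trees, possibly with vertices of infinite
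degree, {\sc Picardello and Woess}~\cite{PiWo} describe all $\la$-harmonic
functions by boundary integrals. Their theorem covers a large set of complex
eigenvalues, including $\la = \rho$ in the $\rho$-transient case, and it displays
an abundance of $\rho$-harmonic functions. Which of them is singled out by the
random walk itself? On any group, a theorem of {\sc Gerl}~\cite{Ge} implies that
every pointwise accumulation point of
\begin{equation}\label{eq:hn}
h_n(x) = \frac{p^{(n)}(x,e)}{p^{(n)}(e,e)}
\end{equation}
is $\rho$-harmonic. The walk has the \emph{strong ratio limit property} if
$(h_n)$ converges. This is necessary for any local limit theorem of the form
$p^{(n)}(x,y) \sim c(x,y)\, c_n\,$, whatever the sequence $(c_n)$ may be.

{\sc Avez}~\cite{Av} proved in 1973 that $h_n \to 1$ when $\Gamma$ is amenable.
For non-amenable groups, convergence is typically deduced from local limit
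theorems, such as those of {\sc Lalley}~\cite{La} for free groups and
{\sc Gou\"ezel}~\cite{Go} for hyperbolic groups. The property is the basic
hypothesis in the theory of ratio limit boundaries of {\sc Woess}~\cite{W-ratio}
and {\sc Dor-On}~\cite{Do}; see {\sc Dor-On, Dussaule and Gekhtman}~\cite{DDG}
for relatively hyperbolic groups. In continuous time, existence of the analogous
limits for symmetric heat kernels was conjectured by {\sc Davies}~\cite{Da}.
{\sc Kozma}~\cite{Ko} disproved this for graphs by an inhomogeneous construction
with two parts which prevail at alternating time scales. To our knowledge, it has
remained undecided whether the property can fail on a group.

The goal of this paper is to show that it can. For each large $d$, we write down a
finitely presented linear group $\Gamma_d = \Z^2 \rtimes (\Z^d * \Z^d)$ with a
natural generating set. Our main result, Theorem \ref{thm:main}, says that for
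simple random walk and a certain generator $a$,
$$
\liminf_{n \to \infty} h_n(a) \le C\, d^{-1/4} \AND
\limsup_{n \to \infty} h_n(a) \ge 1 - C\, d^{-1/4}\,.
$$
Accumulation points always lie in $[0\,,\,1]$, so the oscillation is almost as
large as it can be. The theorem also covers the heat kernel. In addition, it shows
that for a suitable $\alpha$, the sequence $\rho^{-n} n^{\alpha} p^{(n)}(e,e)$
oscillates between positive constants. Such behaviour is familiar from fractal
graphs, see {\sc Grabner and Woess}~\cite{GrWo}.

Let us describe the mechanism informally. The free product $\Z^d * \Z^d$ consists
of lattices, which are the vertices of a tree with infinite degrees. As explained
in \cite[\S 2]{PiWo}, each such vertex gives rise to a boundary point of its own.
{\sc Cartwright}~\cite{Ca} discovered that for large $d$, the return probabilities
on the free product inherit the factor $n^{-d/2}$ from the lattice: a long closed
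walk stays near one vertex of the tree. There are two types of vertices, and they
are equally good. The extension by $\Z^2$ preserves this tie on the exponential
scale, but it penalises the deepest excursions from that vertex. Their depth grows
like $\log n$, and the penalty increases in discrete steps. We arrange that these
steps occur alternately for the two types.

The proof does not rely on this picture. It uses two tools which are also central
in \cite{PiWo}, namely first return recursions along a tree and derivatives of the
Green function with respect to $\la$. In \S \ref{sec:basic}, a Fourier transform
turns $P$ into a random Schr\"odinger operator on the free product; compare with
{\sc Lehner, Neuhauser and Woess}~\cite{LNW} for lamplighter groups. In
\S \ref{sec:tree} we study an inhomogeneous version of the classical free product
equations, for which see \cite[\S 9, \S 17]{W-book}. The alternation of the two
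types is established in \S \ref{sec:types}, and in \S \ref{sec:main} it is
transferred to the random walk. The idea that higher derivatives detect the
dominant free factor is present in {\sc Candellero and Gilch}~\cite{CaGi} and
{\sc Dussaule, Peign\'e and Tapie}~\cite{DPT}. Finally, the appendix
\S \ref{sec:generic} shows that oscillation at a generator can only occur for
exceptional weights.

\section{Basic facts}\label{sec:basic}

By symmetry, $\rho = \limsup_n p^{(n)}(e,e)^{1/n}$ is the norm of $P$ on
$\ell^2(\Gamma)$. For $\la > \rho$, the matrix elements of $(\la\, I - P)^{-1}$ are
given by the \emph{Green function}
$$
G(x,y|\la) = \sum_{n=0}^{\infty} p^{(n)}(x,y)\, \la^{-n-1}\,.
$$
The theorem of \cite{Ge} (see also \cite{W-ratio}) states that for an irreducible,
aperiodic random walk on a group,
\begin{equation}\label{eq:gerl}
p^{(n+1)}(x,y)\big/p^{(n)}(x,y) \to \rho \quad\text{for all }\; x, y\,.
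\end{equation}
Since $h_{2n} \le 1$ by the Cauchy--Schwarz inequality, the accumulation points of
\eqref{eq:hn} are indeed $\rho$-harmonic with values in $[0\,,\,1]$.

Throughout, $d$ is a sufficiently large integer. The letters $c, C > 0$ and the
symbol $O(\cdot)$ refer to \emph{absolute} constants; in particular, these do not
depend on $d$. The symbols $O_d(\cdot)$, $o(\cdot)$ and $\sim$ refer to fixed $d$.

\begin{grp}\label{def:group}
Let $L$ be the largest odd integer with $L \le d^{5/4}$. Let $N$ be the abelian
group with generators $v_j\,$, $j \in \Z$, and relations
$$
v_{j-1} + v_{j+1} = L\, v_j\,.
$$
Then $N \cong \Z^2$, and any two consecutive $v_j$ form a basis. Each isometry of
the index set $\Z$ induces an automorphism of $N$. Let $A$ and $B$ be copies of
$\Z^d$ with bases $a_1\,,\dots, a_d$ and $b_1\,,\dots, b_d\,$, and let
$\Lambda = A * B$ act on $N$ by
$$
a_i : v_j \mapsto v_{1-j} \AND b_i : v_j \mapsto v_{-j} \qquad (i = 1, \dots, d).
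$$
We set
$$
\Gamma = \Gamma_d = N \rtimes \Lambda \AND
S = \{ v_0^{\pm 1},\, a_i^{\pm 1},\, b_i^{\pm 1} : i = 1, \dots, d \}\,,
$$
and write $a = a_1\,$, $b = b_1\,$. The group $\Gamma$ is finitely presented. It is
linear, since it embeds in $\Lambda \times \bigl(\Z^2 \rtimes GL_2(\Z)\bigr)$ and
the right-angled Artin group $\Lambda$ is linear. The set $S$ generates $\Gamma$
because $v_1 = av_0a^{-1}$. From now on, $P$ is \emph{simple random walk,} that
is, $\mu$ is equidistributed on $S$. It is aperiodic, because the relation
$$
(bav_0a^{-1}b^{-1})\,(av_0a^{-1})\,v_0^{-L} = e
$$
has odd length.

Sending all $a_i$ to one involution and all $b_i$ to the other, we map $\Lambda$
onto the infinite dihedral group, whose Cayley graph is a line. We identify that
line with $\Z$ and obtain a \emph{height} function $\hor: \Lambda \to \Z$ with
$\hor(e) = 0$, $\hor(a) = 1$ and $\hor(b) = -1$. Each coset $xA$ occupies two
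heights $\{2j, 2j+1\}$, and each coset $xB$ two heights $\{2j-1,2j\}$. They
correspond to the two parity classes of the lattice. Since $ab$ acts by
$v_j \mapsto v_{j+1}$ and $b$ fixes $v_0\,$,
\begin{equation}\label{eq:conj}
x\, v_0\, x^{-1} = v_{\lceil \hor(x)/2 \rceil} \quad \text{for }\; x \in \Lambda\,.
\end{equation}
\end{grp}

Let $f_n$ be the probability that simple random walk on $\Z^d$ first returns to the
origin at time $2n$. For $d \ge 3$, one has
\begin{equation}\label{eq:fn}
f_n \sim c_d\, n^{-d/2} \quad \text{as }\; n \to \infty\,, \quad\text{with }\; c_d > 0\,,
\end{equation}
see {\sc Chover, Ney and Wainger}~\cite{CNW} or {\sc Doney and Korshunov}~\cite{DoKo}.
We put
$$
U = \sum_{n\ge 1} f_n\,, \quad E = 1+U\,, \quad q_1 = \sum_{n \ge 1} (n-1) f_n\,,\quad
q_2 = \sum_{n \ge 1} n f_n\,, \quad q = q_1+q_2\,.
$$

\begin{lem}\label{lem:lattice}
We have $f_1 = 1/(2d)$ and $\sum_{n \ge 2} n^2 f_n = O(d^{-2})$. In particular,
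$q_1 = O(d^{-2})$, while $U$, $q_2$ and $q$ are all of the form $1/(2d) + O(d^{-2})$.
\end{lem}

\begin{proof}
Let $M_d$ be the mean of the cosines of $d$ independent, uniformly distributed angles.
Then $f_n \le \Ex\, M_d^{2n}$, the probability to be at the origin at time $2n$. Hence
$$
\sum_{n \ge 2} n^2 f_n \le C\, \Ex \bigl[ M_d^4\, (1-M_d^2)^{-3} \bigr]
\le C\, \bigl(\Ex\, M_d^8\bigr)^{1/2} \bigl(\Ex\, (1-M_d^2)^{-6}\bigr)^{1/2}.
$$
We have $\Ex\, M_d^8 = O(d^{-4})$. The last expectation is finite for $d = 13$. It is
non-increasing in $d$ by Jensen's inequality, since $M_{d+1}$ is an average of $d+1$
variables distributed like $M_d\,$.
\end{proof}

\begin{fou}\label{fourier}
A character of $N$ is a sequence $\theta = (\theta_j)_{j \in \Z}$ in $\R/\Z$ with
$\theta_{j-1} + \theta_{j+1} = L\,\theta_j\,$. Henceforth, $\Prob$ and $\Ex$ refer to
Haar measure on the character group. Each pair $(\theta_j\,, \theta_{j+1})$ is uniformly
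distributed on the torus, and the law of $\theta$ is invariant under the isometries of
the index set. Define
$$
W_h = \bigl(1 - \cos 2\pi \theta_{\lceil h/2 \rceil}\bigr)\big/d \in [0\,,\,2/d]\,,
\quad h \in \Z\,.
$$
Let $Q$ be $1/(2d)$ times the adjacency operator of the Cayley graph of $\Lambda$ with
respect to the $a_i^{\pm 1}, b_i^{\pm 1}$, and define on $\ell^2(\Lambda)$
$$
H_{\theta} f(x) = Qf(x) - W_{\hor(x)}\, f(x)\,.
$$
Write the elements of $\Gamma$ as $vx$ with $v \in N$, $x \in \Lambda$, and take the
Fourier transform in $v$. By \eqref{eq:conj}, $P$ becomes the direct integral of the
operators $(d\,H_{\theta} + I)/(2d+1)$. Let $R_{\theta}(x|z)$ be the $(x,e)$-element of
$(z\, I - H_{\theta})^{-1}$ and $R(x|z) = \Ex\, R_{\theta}(x|z)$. Then, for $z > \|Q\|$ and
$x \in \Lambda$,
\begin{equation}\label{eq:GR}
G(x,e|\la) = \frac{2d+1}{d}\, R(x|z)\,, \quad\text{where}\quad \la = \frac{dz+1}{2d+1}\,.
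\end{equation}
Note that such $\la$ exceed $\rho$, since $\rho \le (d\,\|Q\|+1)/(2d+1)$.
\end{fou}

\section{The recursion along the tree}\label{sec:tree}

The cosets of $A$ and $B$ in $\Lambda$ are the vertices of a tree $T$, in which
$x \in \Lambda$ is the edge between $xA$ and $xB$. In the Cayley graph of $\Lambda$,
each coset spans a copy of $\Z^d$, and $x$ is a cut point between its two cosets. If
$\hor(x) = h$, we call the one with heights $\{h, h+1\}$ its \emph{upper} coset and the
other its \emph{lower} coset.

Fix $\theta$ and $z = E + \ep$ with $\ep > 0$. To a path $[x_0\,,\dots, x_n]$ in
$\Lambda$, we assign the weight
$$
(2d)^{-n} \prod_{0 < i < n} \bigl(z + W_{\hor(x_i)}\bigr)^{-1}.
$$
For $\hor(x) = h$, let $\sigma_h^+$ (resp.\ $\sigma_h^-$) be the total weight of the
loops which start at $x$ with a step in the upper (resp.\ lower) coset and end at the
first return to $x$. This depends only on $h$, because the elements of height $0$ form a
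group which acts transitively on each level. For $s_1\,, s_2 \ge 0$, let
$$
Y(s_1\,,s_2) = \sum_{n \ge 1} f_n \Bigl( 1 - (1+s_1)^{1-n} (1+s_2)^{-n} \Bigr).
$$
All partial derivatives of $Y$ of order $j \ge 1$ have the sign $(-1)^{j-1}$, and
$0 \le \partial_i Y \le q_i\,$. By Taylor's formula and Lemma \ref{lem:lattice},
\begin{equation}\label{eq:taylor}
0 \le q_1s_1 + q_2s_2 - Y(s_1\,,s_2) \le C\,(s_1+s_2)^2/d\,.
\end{equation}

\begin{lem}\label{lem:rec}
\emph{(a)} We have $\sigma_h^{\pm} \le U$, and the numbers
$u_h^{\pm} = \ep + W_h + U - \sigma_h^{\mp}$ satisfy
\begin{equation}\label{eq:rec}
u_h^{+} = \ep + W_h + Y(u_h^-\,, u_{h-1}^+) \AND
u_h^{-} = \ep + W_h + Y(u_h^+\,, u_{h+1}^-)\,.
\end{equation}
\emph{(b)} We have $\|Q\| \le E$, and with $\Delta = z + W_0 - \sigma_0^+ - \sigma_0^-\,$,
$$
R_{\theta}(e|z) = 1/\Delta \AND R_{\theta}(a|z) = \sigma_0^+/\Delta\,.
$$
\emph{(c)} Each $u = u_h^{\pm}$ is analytic in $\ep > 0$. For fixed $\ep$, each derivative
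is bounded uniformly in $h$ and $\theta$. Moreover,
$$
1 \le u' \le 1/(1-q) \AND (-1)^{k-1} u^{(k)} \ge 0 \quad (k \ge 1).
$$
\end{lem}

\begin{proof}
Consider a loop which contributes to $\sigma_h^+$. Its steps within the upper coset form a
first return loop in $\Z^d$, say of length $2n$. That loop has $n-1$ intermediate visits at
height $h$ and $n$ at height $h+1$. At each of them, one may insert any number of loops which
start in the other coset of the visited point. Summing over these insertions gives
$$
\sigma_h^+ = \sum_{n \ge 1} f_n\,
(z + W_h - \sigma_h^-)^{1-n}\, (z + W_{h+1} - \sigma_{h+1}^+)^{-n}\,,
$$
and symmetrically for $\sigma_h^-$. To justify convergence, restrict to loops which reach
depth at most $k$ in $T$. Their weights are obtained by iterating these equations $k$ times,
starting from $0$. If all entries on the right are $\le U$, then both brackets are $\ge 1$, so
that the sum is $\le U$. Monotone convergence now yields (a).

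For $\theta = 0$, the total weight of the first return loops at $e$ is at most $2U < z$. Thus
$\sum_n Q^n(e,e)\, z^{-n}$ converges for all $z > E$, whence $\|Q\| \le E$. For arbitrary
$\theta$, we may therefore expand $\bigl((z+W) - Q\bigr)^{-1}$ in a Neumann series, and
decomposing at the visits to $e$ gives $R_{\theta}(e|z) = 1/\Delta$. Decomposing at the first
visit to $e$ shows that the average of $R_{\theta}(a_i^{\pm 1}|z)$ over the $2d$ generators is
$\sigma_0^+\, R_{\theta}(e|z)$. These $2d$ values coincide, since signed permutations of the
$a_i$ are automorphisms of $\Lambda$ which preserve the height. This proves (b).

The series which define $\sigma_h^{\pm}$ are holomorphic and bounded by $U$ for
$\operatorname{Re} z > E$, and they are completely monotone for real $z$. This gives (c), except
for the upper bound on $u'$. That bound follows by differentiating \eqref{eq:rec}.
\end{proof}

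The higher derivatives of $Y$ are singular at $(0,0)$. The relevant quantities are therefore the
sums of the arguments of $Y$ in \eqref{eq:rec}. For the vertices $A$ and $B$ of $T$, these are
$$
t_A = u_0^+ + u_1^- \AND t_B = u_{-1}^+ + u_0^-\,.
$$
The variable $\theta_j$ determines $W$ at the heights $\{2j-1, 2j\}$. The distances of this pair
from $\hor(A) = \{0,1\}$ and from $\hor(B) = \{-1,0\}$ are
$$
\ell_A(j) = |2j-1| - 1 \AND \ell_B(j) = \max\{ 2|j| - 1\,,\, 0\}\,.
$$
Thus $\ell_A$ is even, while $\ell_B(j)$ is odd for $j \ne 0$. Let $\ka$ be the solution in
$(q_2\,,\,1)$ of
$$
(1 - q_2/\ka)(1 - q_2\,\ka) = q_1^2\,.
$$
It exists and is unique, since the left hand side increases from $0$ to $(1-q_2)^2$ on that
interval. By Lemma \ref{lem:lattice}, $\ka = 1/(2d) + O(d^{-2})$. We write $\|\theta_j\|$ for the
distance from $\theta_j$ to $0$ in $\R/\Z$, and for $X \in \{A,B\}$,
$$
\delta_X = \sup_j\, \ka^{\ell_X(j)} \|\theta_j\|^2 \AND
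\bar\delta_X = \sum_j \ka^{\ell_X(j)} \|\theta_j\|^2\,.
$$

\begin{pro}\label{pro:t}
For all $\theta$, all $\ep > 0$ and $X \in \{A,B\}$,
$$
c\,(\ep + \delta_X/d) \le t_X \le C\, (\ep + \bar\delta_X/d)\,.
$$
\end{pro}

\begin{proof}
We first solve the linearised equations. On bounded families $u = (u_h^{\pm})$, let
$(\Lc u)_h^{\pm} = q_1\, u_h^{\mp} + q_2\, u_{h \mp 1}^{\pm}\,$. This is a positive operator with
norm $q < 1$, so that $(I - \Lc)^{-1}$ is positive. We identify a sequence $w = (w_h)$ with the
family $w_h^{\pm} = w_h\,$. Let $\vartheta = q_1/(1-q_2\,\ka) < 1$, so that
$1 - q_2/\ka = q_1 \vartheta$, and define
$$
g_h^+ = g_{-h}^- = \begin{cases} \ka^h\,, & h \ge 0\,,\\ \vartheta\, \ka^{|h|}\,, & h < 0\,. \end{cases}
$$
Substitution shows that $(I - \Lc)g$ vanishes at all $h \ne 0$. At $h = 0$, both of its components
are equal to $c_0 = 1 - q_1 - q_2\,\vartheta\,\ka \in [1/2\,,\,1]$. Therefore
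$\hat w = (I-\Lc)^{-1} w$ is given by $\hat w_h^{\pm} = c_0^{-1} \sum_k g_{h-k}^{\pm}\, w_k\,$, and
\begin{equation}\label{eq:linear}
\hat w_h^+ + \hat w_{h+1}^- = c_1 \sum_{k} \ka^{\dist(k, \{h,h+1\})}\, w_k\,,
\quad\text{where}\quad c_1 = \frac{1 + \vartheta\ka}{c_0} \in [1\,,\,4]\,.
\end{equation}
By \eqref{eq:taylor} and \eqref{eq:rec}, we have $u \le (I-\Lc)^{-1}(\ep + W)$. Since
$$
8\, \|\theta_j\|^2/d \le W_{2j-1} = W_{2j} \le 2\pi^2\, \|\theta_j\|^2/d\,,
$$
the upper bound follows from \eqref{eq:linear}.

For the lower bound, note that $t_X \ge 2\ep$, and fix $k \in \Z$. For any bounded non-negative
source term in the place of $\ep + W$, the right hand side of \eqref{eq:rec} is a monotone contraction
of the cone of bounded non-negative families. Hence $u \ge \tilde u$, where $\tilde u$ is the solution
for the source $w$ with $w_k = W_k$ and $w_l = 0$ for $l \ne k$. As above,
$\tilde u_l^{\pm} \le 2\, W_k\, \ka^{|l-k|}$. Using \eqref{eq:taylor} once more,
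$$
(I - \Lc)\,\tilde u \ge w - \eta\,, \quad\text{where}\quad
\eta_l = \frac{C}{d}\, W_k^2\; \ka^{2\max\{|l-k|-1,\,0\}}\,.
$$
Let $D = \dist(k, \{h,h+1\})$. Then $\dist(l, \{h,h+1\}) \ge D - |l-k|$, so that
$$
\sum_l \ka^{\dist(l, \{h,h+1\})}\, \eta_l
\le \frac{C}{d}\, W_k^2\, \ka^{D} \Bigl( 1 + 2\sum_{i \ge 1} \ka^{i-2} \Bigr)
= O\bigl(W_k^2\, \ka^D\bigr).
$$
As $W_k \le 2/d$, formula \eqref{eq:linear} gives $u_h^+ + u_{h+1}^- \ge \ka^D\, W_k/2$ for large $d$.
It remains to take the supremum over $k$.
\end{proof}

\section{Comparison of the two types of vertices}\label{sec:types}

We fix the order $m$ of the derivative which will be used in \S \ref{sec:main}, along with an
exponent $r$:
$$
m = \lceil d/2 \rceil + 2 \AND r = m + 1 - d/2 \in \{ 3\,,\, 7/2\}\,.
$$
The object of this section is to compare
$$
J_A(\ep) = \Ex\, t_A^{-r} \AND J_B(\ep) = \Ex\, t_B^{-r}\,.
$$
Both are decreasing in $\ep$ by Lemma \ref{lem:rec}(c). We write $J = J_A + J_B\,$.

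Let $\zeta > 1$ satisfy $\zeta + 1/\zeta = L$, and define $Z$ and $\beta$ by $Z = \ka\,\zeta$ and
$\zeta = \ka^{-\beta}$. Then $Z = \frac12\, d^{1/4} \bigl(1 + O(1/d)\bigr)$. As $d \to \infty$, we have
$\beta \to 5/4$ and $16L^2Z^2\ka^3 \to 1/2$. Thus, for large $d$,
\begin{equation}\label{eq:par}
2 \le Z < 1/\ka\,, \qquad 16\, L^2 Z^2 \ka^3 \le 1 \AND 6/5 \le \beta \le 2\,.
\end{equation}
Finally, let $X(n) = A$ for odd $n$ and $X(n) = B$ for even $n$.

\begin{lem}\label{lem:prob}
For all sufficiently large $n$, the following holds.
\\[4pt]
\emph{(a)} $\;\Prob\bigl[\, \bar\delta_{X(n)} \le C\,\ka^{n+1} \bigr] \ge 2\, Z^2\, \zeta^{-n-1}$.
\\[4pt]
\emph{(b)} $\;\Prob\bigl[\, \delta_{X(n)} \le y\, \bigr] \le 4\, y\, Z^{1-n} \max\{ 1\,,\, y/\ka^n\}\;$
for every $y > 0$.
\end{lem}

\begin{proof}
Let $n \ge 3$ and $\ell = \ell_{X(n)}\,$. The set $\{ j : \ell(j) \le n-1\}$ is an interval of $n+1$
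integers. Shifting the indices, we may suppose that it is $\{0, \dots, n\}$. Then
$$
\ell(0) = \ell(n) = n-1 \AND n - 1 - 2\min\{j, n-j\} \le \ell(j) \le n-3 \quad (0 < j < n),
$$
while outside this interval, $\ell$ takes each of the values $n+1, n+3, \dots$ twice.

The \emph{real} solutions of $\xi_{j-1} + \xi_{j+1} = L\, \xi_j$ are
$$
\xi_j = \frac{\xi_0\, D_{n-j} + \xi_n\, D_j}{D_n}\,, \quad\text{where}\quad
D_j = \frac{\zeta^j - \zeta^{-j}}{\zeta - \zeta^{-1}}\,.
$$
We have $\zeta^{n-1} \le D_n \le 2\,\zeta^{n-1}$ and $D_j/D_n \le \zeta^{j-n}$ for $0 \le j \le n$. In the
coordinates $(\xi_0\,,\xi_1)$, the set $\Omega(s)$ of solutions with $|\xi_0|, |\xi_n| \le s$ has area
$4s^2/D_n\,$.

(a) On $\Omega(\ka)$, we have $|\xi_j| \le 2\ka\, \zeta^{-\min\{j,n-j\}} < 1/2$ for $0 \le j \le n$. So this
set projects injectively to a set of characters with probability
$4\ka^2/D_n \ge 2Z^2\zeta^{-n-1}$. For those characters,
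$$
\bar\delta_{X(n)} \le 8\,\ka^{n+1} \sum_{i \ge 0} Z^{-2i} + 2\,\ka^{n+1}\sum_{i \ge 0} \ka^{2i}
\le C\, \ka^{n+1}.
$$

(b) We first show that for all $n \ge 3$,
\begin{equation}\label{eq:small}
\Prob\bigl[\, \delta_{X(n)} \le y\, \bigr] \le 4\, y\, Z^{1-n}\,, \quad\text{if }\; y \le Z^2 \ka^n.
\end{equation}
Suppose that $\delta_{X(n)} \le y$, and let $\xi_j \in [-1/2\,,\,1/2)$ represent $\theta_j\,$. For
$0 < j < n$, we have $\xi_j^2 \le Z^2\ka^3$, whence $|\xi_j| \le 1/(4L)$ by \eqref{eq:par}. At most one
neighbour of such an index $j$ is an endpoint. Therefore the integer
$\xi_{j-1} + \xi_{j+1} - L\,\xi_j$ has modulus at most $\frac12 + \frac{1}{4L} + \frac14 < 1$, and it
vanishes. Thus $(\xi_0\,,\dots,\xi_n)$ lies in $\Omega(s)$ with $s^2 = y\,\ka^{1-n}$, which gives
\eqref{eq:small}.

If $y > Z^2\ka^n$, let $i \ge 1$ be minimal such that $y \le Z^2\ka^{n-2i}$. Then
$y/\ka^n > Z^2\ka^{2-2i} \ge Z^{2i}$. If $n - 2i \ge 3$, then (b) follows from \eqref{eq:small} with
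$n-2i$ in the place of $n$. Otherwise $y > \ka^4$, and the proposed bound is at least
$\ka^8 (\ka Z)^{-n}$. This exceeds $1$ for large $n$.
\end{proof}

\begin{pro}\label{pro:J}
Let $\ep_n = \ka^n/d$ and $\tilde J(\ep) = \ep^r (d\ep)^{-\beta} J(\ep)$. For all sufficiently large $n$,
$$
J_{X(n)}(\ep_n) \le \frac{C}{Z}\, J(\ep_n)\,, \qquad
\tilde J(\ep_n) \ge c\, Z^2 \AND \tilde J(Z\ep_n) \le C\, Z^{3-\beta}\,.
$$
As $\ep \to 0$, the function $\tilde J(\ep)$ stays between two positive constants depending on $d$. In
particular, $J(\ep) \to \infty$.
\end{pro}

\begin{proof}
Proposition \ref{pro:t} and Lemma \ref{lem:prob}(a), applied to $n-1$, give
\begin{equation}\label{eq:Jlow}
\ep_n^r\, J_{X(n-1)}(\ep_n) \ge c\, Z^2\, \zeta^{-n}.
\end{equation}
Next, let $\ep = y/d$. When $y$ is replaced by $sy$, the bound of Lemma \ref{lem:prob}(b) is multiplied
by at most $\max\{1, s^2\}$. Since $r \ge 3$, Proposition \ref{pro:t} yields
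\begin{equation}\label{eq:Jup}
\ep^r J_{X(n)}(\ep) \le C \int_0^{\infty} \frac{\Prob[\,\delta_{X(n)} \le sy\,]}{(1+s)^{r+1}}\, ds
\le C\, y\, Z^{1-n} \max\{1\,,\, y/\ka^n\}\,.
\end{equation}
For $y = \ka^n$, the right hand side is $C\,Z\,\zeta^{-n}$. Together with \eqref{eq:Jlow} and
$(d\ep_n)^{\beta} = \zeta^{-n}$, this proves the first two inequalities. For $y = Z\ka^n \le \ka^{n-1}$, we
apply \eqref{eq:Jup} to $n$ and to $n-1$. In both cases the bound is $C\,Z^3\zeta^{-n}$, which proves the
third inequality. The last statements follow since $J$ is monotone, $\ep_{n+1}/\ep_n$ is constant, and
$\beta < r$.
\end{proof}

\section{Derivatives of the Green function and oscillation of the ratios}\label{sec:main}

We now differentiate $m$ times with respect to $z$, or equivalently, $\ep$. We may assume that
$\ep \le 1/d$, so that all $u_h^{\pm}$ are $O(1/d)$ and $\Delta = 1 + O(1/d)$, uniformly in $\theta$. The
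symbol $o(\cdot)$ refers to $\ep \to 0$, unless stated otherwise.

The law of $(W_h)$ is invariant under $h \mapsto h+2$ and $h \mapsto 1-h$, and the second map exchanges
upper and lower cosets. Therefore, as random functions of $\ep$, the $u_h^{\pm}$ have only two
distributions. Those $u_h^-$ with $h$ even and those $u_h^+$ with $h$ odd are distributed like
$u_A = u_0^-\,$, and all others like $u_B = u_0^+\,$. In the equation \eqref{eq:rec} for $u_A\,$, the two
arguments of $Y$ have the sum $t_A\,$, and each of them is distributed like $u_B\,$. The same holds with
$A$ and $B$ exchanged. We set
$$
x_A = \Ex\, \bigl|u_A^{(m)}\bigr| \AND x_B = \Ex\, \bigl|u_B^{(m)}\bigr|\,.
$$

\begin{lem}\label{lem:derive}
There is $\gamma = \gamma(d) > 0$ such that
$$
\gamma\, J_A - o(J) \le x_A \le C\, \gamma\, J_A + q\, x_B + o(J)\,,
$$
and likewise with $A$ and $B$ exchanged. Moreover, consider a product of derivatives of some of the
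$u_h^{\pm}$, with orders $1 \le k_i < m$ such that $\sum_i (k_i - 1) \le m-2$. Then the expectation of its
modulus is $o(J)$.
\end{lem}

\begin{proof}
Write $t = s_1 + s_2\,$. By \eqref{eq:fn}, each partial derivative $\partial^j Y(s_1\,,s_2)$ of order $j$ is
$O_d\bigl( \sum_n n^{j - d/2} (1+t)^{1-n} \bigr)$. Thus, for small $t$,
\begin{equation}\label{eq:Yj}
\partial^j Y = O_d\bigl( t^{d/2-1-j} + \log (1/t) \bigr).
\end{equation}
For $j = m$ the series diverges at $t=0$, and \eqref{eq:fn} gives more precisely
\begin{equation}\label{eq:Ym}
\bigl|(\partial_1 + \partial_2)^m\, Y\bigr| \sim \sum_n (2n)^m f_n\, e^{-nt} \sim \gamma\, t^{-r}
\quad\text{as }\; t \to 0\,,
\end{equation}
which defines $\gamma$. Since $J \to \infty$, we have the following principle. If a random variable is
uniformly $o(t_X^{-r})$ as $t_X \to 0$, and bounded when $t_X$ stays away from $0$, then its expectation
is $o(J)$.

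Let $\|\cdot\|_{[k]}$ be the norm of $L^{(m-1)/(k-1)}(\Prob)$. This is the $L^{\infty}$-norm for $k=1$ and
the $L^1$-norm for $k = m$. Put $K = J^{1/(m-1)}$. For $2 \le j < m$, we have
$$
(j + 1 - d/2)\,\frac{m-1}{j-1} < r\,,
$$
as this is equivalent with $(m-j)(d/2 - 2) > 0$. Hence \eqref{eq:Yj} and the above principle show that,
with the arguments of \eqref{eq:rec},
\begin{equation}\label{eq:Ynorm}
\| \partial^j Y \|_{[j]} = o(K^{j-1}) \quad\text{for }\; 2 \le j < m\,.
\end{equation}

Let $M_k = \max_X \|u_X^{(k)}\|_{[k]}\,$. This is finite for $\ep > 0$, and $M_1 \le 2$. We claim that
$M_k = o(K^{k-1})$ for $2 \le k < m$. Differentiate \eqref{eq:rec} $k$ times, where $2 \le k \le m$. By the
chain rule, $u_X^{(k)}$ is a finite sum of terms
\begin{equation}\label{eq:faa}
\partial^j Y \cdot \prod_{i=1}^j w_i^{(k_i)}\,, \qquad k_i \ge 1\,,\quad k_1 + \dots + k_j = k\,,
\end{equation}
where each $w_i$ is one of the two arguments of $Y$. All these terms have the sign $(-1)^{k-1}$. Suppose
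that the claim holds for orders below $k$. Since $(j-1) + \sum_i (k_i - 1) = k-1$, H\"older's inequality
and \eqref{eq:Ynorm} show that each term with $2 \le j < m$ has $\|\cdot\|_{[k]}$-norm $o(K^{k-1})$. The two
terms with $j = 1$ contribute at most $q\,M_k\,$. For $k < m$ there are no other terms, so that
$(1-q)M_k = o(K^{k-1})$. This proves the claim by induction. The last statement of the lemma follows,
since H\"older's inequality bounds the expectation in question by $O_d(K^{m-2}) = o(J)$.

Now let $k = m$ and $X = A$. We have just seen that the terms \eqref{eq:faa} with $2 \le j < m$ contribute
$o(J)$ to $x_A\,$. The terms with $j = 1$ contribute between $0$ and $q\, x_B\,$. Those with $j = m$ contain
only first derivatives of the $w_i\,$. By Lemma \ref{lem:rec}(c), the modulus of their sum lies between
$|(\partial_1 + \partial_2)^m Y|$ and $(1-q)^{-m}$ times that quantity. By \eqref{eq:Ym}, the expectation of
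$|(\partial_1 + \partial_2)^m Y|$ is $\gamma J_A + o(J)$. Finally, $(1-q)^{-m}$ is bounded by an absolute
constant, because $q = O(1/d)$ and $m \le d$.
\end{proof}

\begin{pro}\label{pro:R}
For all sufficiently small $\ep$ and $z = E + \ep$,
$$
c\, \gamma\, J(\ep) \le (-1)^m R^{(m)}(e|z) \le C\, \gamma\, J(\ep)\,,
$$
and the quotient $\Phi(\ep) = R^{(m)}(a|z)\big/R^{(m)}(e|z)$ satisfies
$$
\Phi(\ep) \le C\, \Bigl( \frac{J_A(\ep)}{J(\ep)} + \frac1d \Bigr) \AND
1 - \Phi(\ep) \le C\, \Bigl( \frac{J_B(\ep)}{J(\ep)} + \frac1d \Bigr).
$$
\end{pro}

\begin{proof}
Adding the inequalities of Lemma \ref{lem:derive} for $A$ and $B$, and then using them separately, we get
for small $\ep$
\begin{equation}\label{eq:x}
c\,\gamma\, J \le x_A + x_B \le C\,\gamma\, J \AND x_X \le C\,\gamma\,(J_X + J/d)\,.
\end{equation}
Differentiate the formulas of Lemma \ref{lem:rec}(b) $m$ times and take expectations. The two operations
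commute by Cauchy's estimates. Apart from the terms which contain an $m^{\text{th}}$ derivative of
$\sigma_0^{\pm}$, we only obtain bounded multiples of products as in the last statement of Lemma
\ref{lem:derive}, the empty product included. Furthermore,
$(-1)^m (\sigma_0^+)^{(m)} = |u_A^{(m)}|$ and $(-1)^m (\sigma_0^-)^{(m)} = |u_B^{(m)}|$. Thus
$$
\begin{aligned}
(-1)^m R^{(m)}(e|z) &= \Ex\, \frac{|u_A^{(m)}| + |u_B^{(m)}|}{\Delta^2} + o(J)
= \bigl(1 + O(1/d)\bigr)(x_A + x_B)\,,\\[3pt]
(-1)^m R^{(m)}(a|z) &= \Ex\, \frac{|u_A^{(m)}|}{\Delta}
+ \Ex\, \frac{\sigma_0^+ \bigl(|u_A^{(m)}| + |u_B^{(m)}|\bigr)}{\Delta^2} + o(J)\\
&= x_A + O(1/d)\,(x_A + x_B)\,,
\end{aligned}
$$
where we used $\sigma_0^+ \le U = O(1/d)$. So $\Phi = x_A/(x_A+x_B) + O(1/d)$, and \eqref{eq:x} completes
the proof.
\end{proof}

We can now prove our main result. We write $k_t(x,y)$ for the \emph{heat kernel,} that is, the
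$(x,y)$-element of $e^{-t(I-P)}$.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that for all sufficiently large $d$, simple random walk on the
finitely presented linear group $\Gamma_d$ of \eqref{def:group} has the following properties.
\\[4pt]
\emph{(a)} It is aperiodic and does not have the strong ratio limit property. Indeed,
$$
\liminf_{n \to \infty} \frac{p^{(n)}(a,e)}{p^{(n)}(e,e)} \le C\, d^{-1/4} \AND
\limsup_{n \to \infty} \frac{p^{(n)}(a,e)}{p^{(n)}(e,e)} \ge 1 - C\, d^{-1/4}\,.
$$
\emph{(b)} The same two inequalities hold for $k_t(a,e)/k_t(e,e)$, as $t \to \infty$.
\\[4pt]
\emph{(c)} With $\alpha = d/2 + \beta$,
$$
0 < \liminf_{n \to \infty} \frac{p^{(n)}(e,e)}{\rho^n\, n^{-\alpha}}
< \limsup_{n \to \infty} \frac{p^{(n)}(e,e)}{\rho^n\, n^{-\alpha}} < \infty\,.
$$
\end{thm}

\begin{proof}
By Propositions \ref{pro:J} and \ref{pro:R}, $|R^{(m)}(e|z)| \to \infty$ as $z \downarrow E$. In view of
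\eqref{eq:GR} and Lemma \ref{lem:rec}(b), this shows that
$$
\rho = \frac{dE+1}{2d+1} \AND \la - \rho = \frac{d\,\ep}{2d+1}\,.
$$
The same propositions yield $\Phi(\ep_n) \le C\,d^{-1/4}$ for large odd $n$ and
$\Phi(\ep_n) \ge 1 - C\,d^{-1/4}$ for large even $n$. Now
$\Phi(\ep) = G^{(m)}(a,e|\la)/G^{(m)}(e,e|\la)$, and
\begin{equation}\label{eq:abel}
(-1)^m G^{(m)}(x,e|\la) = \sum_{n \ge 0} \frac{(n+m)!}{n!}\, \frac{p^{(n)}(x,e)}{\la^{n+m+1}}
= \int_0^{\infty} t^m\, e^{(1-\la)t}\, k_t(x,e)\, dt\,.
\end{equation}
For $x = e$, these expressions tend to infinity as $\la \downarrow \rho$, while each bounded range of $n$ or
$t$ makes a bounded contribution. Therefore every accumulation point of $\Phi(\ep)$ as $\ep \to 0$ lies
between the lower and the upper limit of $h_n(a)$, and also between those of $k_t(a,e)/k_t(e,e)$. This
proves (a) and (b).

For (c), let $c_n = \rho^{-n} p^{(n)}(e,e)$ and $\tau = m+1-\alpha = r - \beta > 0$. If $n^{\alpha} c_n$ had a
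finite positive limit, then by \eqref{eq:abel}, so would $\ep^{\tau} |R^{(m)}(e|E+\ep)|$ as $\ep \to 0$.
However, by Propositions \ref{pro:J} and \ref{pro:R}, the quotient of its values at $Z\ep_n$ and at $\ep_n$
is eventually at most $C Z^{1-\beta} \le C Z^{-1/5}$. This is less than $1/2$ when $d$ is large.

It remains to bound $n^{\alpha} c_n$ away from $0$ and $\infty$. By the same propositions and
\eqref{eq:abel}, the expression $M^{-\tau} \sum_n n^m c_n\, e^{-n/M}$ stays between positive constants as
$M \to \infty$. The sequence $(c_{2n})$ is non-increasing by the spectral theorem, and $c_{n+1}/c_n \to 1$
by \eqref{eq:gerl}. Hence $c_n \le 2c_k$ whenever $n \ge k$ and $k$ is large. Looking at the terms with
$M/2 \le n \le M$, we find $c_M = O_d(M^{-\alpha})$. Consequently, the terms with $n \le \eta M$ contribute
$O_d\bigl((\eta M)^{\tau}\bigr)$, which is less than half of the sum for a small fixed $\eta > 0$. The
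remaining terms contribute $O_d\bigl(c_{\lfloor \eta M \rfloor}\, M^{m+1}\bigr)$. Thus
$M^{\alpha} c_{\lfloor \eta M \rfloor}$ is bounded below by a positive constant.
\end{proof}

In particular, there are no positive numbers $c(x,y)$ and no sequence $(c_n)$ such that
$p^{(n)}(x,y) \sim c(x,y)\,c_n$ for all $x,y \in \Gamma_d\,$. The theorem also has a combinatorial reading.

\begin{cor}\label{cor:words}
Choose uniformly at random a word of length $n$ over $S$ which represents the identity of $\Gamma_d\,$. As
$n \to \infty$, the expected proportion of its letters which belong to $A$ has lower limit at most
$C\,d^{-1/4}$ and upper limit at least $1 - C\,d^{-1/4}$.
\end{cor}

\begin{proof}
The set of these words is invariant under cyclic permutations. So the expected proportion is the
probability that the first letter belongs to $A$, namely
$$
\frac{d}{2d+1}\, \frac{p^{(n-1)}(a,e)}{p^{(n)}(e,e)} = \Bigl( \frac{d}{dE+1} + o(1) \Bigr)\, h_n(a)\,,
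$$
by \eqref{eq:gerl}. Here $d/(dE+1) = 1 + O(1/d)$.
\end{proof}

We have not tried to find the least admissible $d$. Nor do we address whether the analogue of Theorem
\ref{thm:main}(b) holds on the universal cover of some compact Riemannian manifold.

\section{Appendix: remarks on generic weights}\label{sec:generic}

The two free factors in our example carry exactly the same weight. A convexity argument shows that some
coincidence of this kind is unavoidable, if the ratios are to oscillate at a generator. Let now $\Gamma$ be
any group with a finite symmetric generating set $S$ whose Cayley graph is not bipartite. For a real
symmetric function $\nu$ on $S$, let $\|\nu\|$ be the norm of convolution by $\nu$ on $\ell^2(\Gamma)$.

\begin{pro}\label{pro:generic}
Let $\mu$ be a symmetric probability measure with support $S$. If $\nu \mapsto \|\nu\|$ is differentiable
at $\mu$, then $h_n(x)$ converges for every $x \in S$. This is the case for Lebesgue almost every such
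$\mu$.
\end{pro}

\begin{proof}
Let $\phi_n$ be the unit vector in $\ell^2(\Gamma)$ which is a positive multiple of $p^{(n)}(\cdot\,,e)$.
Then $h_{2n}(x)$ is the inner product of $\phi_n$ with its left translate by $x$. Therefore
$\sum_x \nu(x)\,h_{2n}(x) \le \|\nu\|$ for all $\nu$. By \eqref{eq:gerl}, any accumulation point $h$ of
$(h_n)$ is also one of $(h_{2n})$, and $\sum_x \mu(x)\, h(x) = \rho = \|\mu\|$. Thus the restriction of the
symmetric function $h$ to $S$ is a subgradient of the norm at $\mu$. At a point of differentiability, there
is only one subgradient. A convex function is differentiable almost everywhere, and by homogeneity, this
remains true within the simplex of symmetric probability measures.
\end{proof}

In particular, on $\Gamma_d\,$, the spectral radius is not differentiable with respect to the weights at
simple random walk.

\end{document}
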